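# Point relaxation without critical slowing down: nearly optimal work estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that point over-relaxation can solve discrete elliptic problems with nearly linear work. Consider the standard $(2d+1)$-point discretization of a diffusion operator with bounded variable coefficients, in dimension $d\ge2$, with $N$ unknowns and correlation length $\xi$. Optimal successive over-relaxation takes on the order of $N\xi$ updates to reduce the error by a fixed factor. We construct a fixed sequence of $O(N\log^8(2\xi))$ single-site updates which halves every error in the energy norm. Each update has relaxation factor $1$ or $2$, so the energy never increases, and neither coarse-grid unknowns nor auxiliary vectors are used. The same sequence, read as a Monte Carlo method, samples the lattice free field with dynamical exponent $z=0$, uniformly in the volume. This disproves the long-suspected barrier $z\ge1$ for local updates of the free field. We also prove that the barrier does hold, for every update order, if a single relaxation factor is used throughout. The construction replaces each coarse correction of a multilevel method by a surrogate composed of coordinate reflections.

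## 1. Introduction

Point relaxation is the most elementary tool for discretized elliptic equations and for the simulation of lattice fields. One unknown is changed at a time, using only its nearest neighbors, and nothing is stored except the current iterate. Its weakness is that smooth errors decay slowly. On a grid with $N$ unknowns and correlation length $\xi$ (for the Poisson equation, $\xi$ is the number of grid points per direction), the Gauss–Seidel method needs on the order of $N\xi^2$ updates to halve the error.

Young's theory of successive over-relaxation (SOR) lowers the work to order $N\xi$ [21]. The influence of the ordering of the unknowns was studied soon afterwards by Varga [20], and more recently by Oswald and Zhou [19]. Jacobi iterations with varying relaxation factors can be tuned to a comparable speed [2]. We know of no ordering, and no choice of factors, for which less than order $N\xi$ has been shown to suffice. Multigrid methods are much faster, but their coarse corrections change many unknowns at once.

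The same question has a long history in lattice field theory. There, the number of updates per site needed to decorrelate a configuration is written as $\xi^z$, and $z>0$ is called critical slowing down. For the free field, the heat bath has $z=2$ and Adler's over-relaxation has $z=1$ [1, 18], whereas the nonlocal multigrid Monte Carlo method has $z=0$ [10, 15]. Bathas and Neuberger [3] showed that a class of generalizations of over-relaxation cannot improve on $z=1$, and proposed this value as a possible barrier for local algorithms. Horváth and Kennedy [11] found that lexicographic sweeps can remove the slowing down for functions of the zero Fourier mode, at the price of $z=2$ for other observables. They describe the barrier for the slowest observable as conventional wisdom which "has not been proved even for free field theory." In one dimension, simulations indicate $z=1/2$ for event-chain Monte Carlo, a nonlinear method in which the state determines the next active site [17]. For the harmonic chain, Eberle and Lörler [9] prove an upper bound corresponding to $z=1$ for a variant of that method.

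In this paper, we determine, up to logarithmic factors, the least work that point relaxation needs in any dimension $d\ge2$. The order of the updates is fixed in advance and sites may be revisited freely. If the relaxation factors stay away from $2$, every order needs at least a multiple of $N\xi^2$ updates. If all factors are equal, every order needs at least a multiple of $N\xi$ updates (Theorem 5.3). However, with the two factors $1$ and $2$, a suitable order needs only $O(N\log^8(2\xi))$ updates (Theorem 5.1). These two factors give the heat-bath and microcanonical steps of the usual hybrid over-relaxation algorithm. Consequently, that algorithm has no critical slowing down for the free field once its steps are properly arranged (Corollary 6.2).

The mechanism is as follows. An update with factor $2$ is a reflection in the energy inner product. We compose such reflections into an isometry which turns a single nodal function into a coarse hat function, up to a nodal remainder. A Gauss–Seidel step, conjugated by this isometry, then acts as a coarse correction. The isometry can change only a few values at a time and cannot create energy. Therefore, the main task is to assemble a hat function site by site, in nearly linear time, without passing through states of high energy.

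Several known tools are used. Local reflections are generated with the help of a theorem of Eaton and Perlman [8] and the Solovay–Kitaev recursion [7, 16]. The final convergence argument follows Bramble, Pasciak, Wang, and Xu [4]. The device of losing only a factor $1+1/\log\xi$ on each scale is familiar from the construction of low-stretch spanning trees.

Our estimates concern the total number of updates in a sequential method. The sequence we construct is not a succession of sweeps through a permutation of the sites, and we make no claim about its parallel depth or its efficiency at practical grid sizes.

## 2. Notation and outline

Fix $d\ge2$ and $\Lambda\ge1$. Let $n\ge4$ be an integer and let $0\le m\le1$. We treat two types of boundary conditions simultaneously.

- **(D)** $V=\{1,\dots,n-1\}^d$, and grid functions are extended by zero to $\mathbb Z^d$.
- **(P)** $V=(\mathbb Z/n\mathbb Z)^d$ and $m\ge1/n$.

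Every nearest-neighbor edge $xy$ carries a weight $\kappa_{xy}\in[1,\Lambda]$. The matrix $\mathsf A$ and the energy inner product on $\mathbb R^V$ are defined by

$$
\langle u,v\rangle=u^\top\mathsf A v=\sum_{xy}\kappa_{xy}\big(u(x)-u(y)\big)\big(v(x)-v(y)\big)+m^2\sum_x u(x)v(x). \tag{2.1}
$$

Unless stated otherwise, norms, adjoints, and orthogonality on $\mathbb R^V$ refer to this inner product. Set

$$
N=|V|,\qquad \xi=\min\{n,1/m\},\qquad L=\log_2(2\xi).
$$

We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $d$ and $\Lambda$. The mass term and the discrete Friedrichs inequality give

$$
\xi^{-2}\sum_x u(x)^2\lesssim\|u\|^2 . \tag{2.2}
$$

For $v\neq0$, let $P_v$ be the orthogonal projection onto $v$ and let $S_v=I-2P_v$. Denote the indicator of a site $x$ by $1_x$, and put $e_x=1_x/\|1_x\|$, $P_x=P_{e_x}$, and $S_x=S_{e_x}$. For $U\subseteq V$, let $H_U$ be the span of the $e_x$ with $x\in U$.

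A *point relaxation* for $\mathsf Au=f$ at the site $x$, with factor $\omega\in[0,2]$, is the update

$$
u(x)\leftarrow u(x)+\omega\,\frac{(f-\mathsf Au)(x)}{\mathsf A_{xx}} . \tag{2.3}
$$

It multiplies the error by $I-\omega P_x$, which has norm at most one. A *schedule* of length $T$ is a sequence $(x_t,\omega_t)_{t=1}^T$. It may depend on $\mathsf A$, but not on $f$ or on the iterates. Its *error operator* is

$$
W=(I-\omega_TP_{x_T})\cdots(I-\omega_1P_{x_1}).
$$

Our problem is to find the shortest schedules with $\|W\|\le1/2$.

Section 3 shows that every reflection supported in a small patch has an accurate surrogate made of point relaxations. Section 4 joins these surrogates to form coarse corrections. The upper and lower work estimates are proved in Section 5 and transferred to the free field in Section 6. Section 7 comments on the computation of the schedule. Two proofs which follow standard lines are deferred to Appendix A.

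## 3. Surrogate reflections

In this section, we study the group generated by the updates with $\omega=2$ on a bounded set of sites. A *patch* is a translate $U\subseteq V$ of $\{-1,0,1\}^d$, and $k=3^d$ is its cardinality. Since $n\ge4$, every site and every pair of adjacent sites of $V$ lies in a patch.

### 3.1. The local reflection group

If $0\neq v\in H_U$, then $S_v$ preserves $H_U$ and is the identity on $H_U^\perp$. Its action on $H_U$ is determined by the principal submatrix $\mathsf A_U$. As the weights and the mass vary over their ranges, these submatrices lie in a compact family $\mathcal K$ of positive definite $k\times k$ matrices, depending only on $d$ and $\Lambda$.

We use two published results. First, *an infinite, irreducible, closed subgroup of $O(k)$ which is topologically generated by reflections equals $O(k)$* [8]. Second, *a finite irreducible real reflection group of rank $k\ge9$ is of type $A_k$, $B_k$, or $D_k$* [12, Chapter 2]. In these three types, two unit roots are either orthogonal or have an inner product of modulus at least $1/2$.

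**Lemma 3.1.** *For every matrix in $\mathcal K$, the reflections $S_x$, $x\in U$, generate a dense subgroup of the orthogonal group of $H_U$.*

*Proof.* A subspace which is invariant under $S_x$ either contains $e_x$ or is orthogonal to it. For distinct $x,y\in U$, we have $\langle e_x,e_y\rangle\neq0$ exactly when $x$ and $y$ are adjacent. Since $U$ is connected, an invariant subspace contains all of the $e_x$ or is orthogonal to all of them. Hence, the group is irreducible.

Suppose that it is finite. Let $x$ be the center of $U$ and let $y_1,\dots,y_{2d}$ be its neighbors. No two neighbors are adjacent, so the $e_{y_i}$ are orthonormal. By the classification,

$$
\sum_{i=1}^{2d}\langle e_x,e_{y_i}\rangle^2\ge\frac{2d}{4}\ge1 .
$$

Bessel's inequality then places $e_x$ in the span of the $e_{y_i}$, which is impossible. Thus, the group is infinite, and the theorem of Eaton and Perlman applies to its closure. $\square$

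### 3.2. Short products of reflections

We need a quantitative form of Lemma 3.1 which is uniform in the local stencil.

**Proposition 3.2.** *Let $U$ be a patch, $0\ne v\in H_U$, and $0<\varepsilon\le1/2$. There is a product $\widetilde S_v$ of $\lesssim\log^4(1/\varepsilon)$ reflections $S_x$, $x\in U$, such that*

$$
\|\widetilde S_v-S_v\|\le\varepsilon .
$$

This is a version of the Solovay–Kitaev theorem. Appendix A contains a proof, including the uniformity over $\mathcal K$.

## 4. Surrogate coarse corrections

In this section, we express the corrections of a multilevel method through point relaxations. The coarse functions introduced below enter only the design of the schedule. They are never stored or evaluated while it runs.

### 4.1. A multilevel system

If $\xi\ge8$, let $h_1<\dots<h_J$ be the numbers of the form $n/2^i$, $i\in\mathbb N$, which lie in $[1,\xi/4]$. Then $h_1<2$, $h_{j+1}=2h_j$, $h_J>\xi/8$, and $J\le L$. If $\xi<8$, set $J=0$.

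Let $\Omega$ be the cube $(0,n)^d$ in case (D) and the torus $(\mathbb R/n\mathbb Z)^d$ in case (P). For $h=h_j$ and every point $a$ of the grid $h\mathbb Z^d$ in $\Omega$, define the hat function

$$
\varphi_{h,a}(x)=\prod_{i=1}^d\big(1-|x_i-a_i|/h\big)_+ .
$$

It vanishes outside an open cube of side $2h\le n/2$. In case (P), we work in a lift of this cube to $\mathbb R^d$. Functions on $\Omega$ are identified with their restrictions to $V$ whenever an energy norm is taken.

One elementary estimate will be used repeatedly. Suppose that $|g|\le1$ and that $g$ vanishes outside an open cube in $\Omega$ of side $r\in[1/2,\xi/2]$. If $g$ has Lipschitz constant at most $K/r$ in each coordinate, where $K\ge1$, then

$$
\|g\|\lesssim K\,r^{(d-2)/2}. \tag{4.1}
$$

Indeed, only $\lesssim r^d$ terms in (2.1) are nonzero, and $m\le1/\xi\le1/r$.

By (4.1), there is a constant $c_0>0$, depending only on $d$ and $\Lambda$, such that all members of

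$$
\mathcal B_0=\{e_x/2:x\in V\},\qquad \mathcal B_j=\big\{c_0h_j^{-(d-2)/2}\varphi_{h_j,a}\big\}_a,\quad 1\le j\le J,
$$

have norm at most $1/2$. Note that $|\mathcal B_j|\lesssim Nh_j^{-d}$ for $j\ge1$.

**Lemma 4.1.** *Every $u\in\mathbb R^V$ can be written as $u=u_0+\dots+u_J$, with $u_j=\sum_{v\in\mathcal B_j}\alpha_vv$, in such a way that, for every $j$,*

$$
\sum_{v\in\mathcal B_j}\alpha_v^2\lesssim\|u\|^2,\qquad \|u_j+\dots+u_J\|\lesssim\|u\| .
$$

The proof is given in Appendix A.

### 4.2. Paths of low energy

Let $v\in\mathcal B_j$, $j\ge1$, have width $h=h_j$ and center $a$. Its support is the nonempty lattice box $K_v=\{x\in V:|x-a|_\infty<h\}$. A *path of length $M$ to $v$* is a sequence $(x_t,w_t)_{t=0}^M$ in $K_v\times\mathbb R^V$ with the following properties:

- $w_0=0$ and $w_M=v$;
- $x_{t+1}$ is equal or adjacent to $x_t$;
- $w_{t+1}-w_t$ is a multiple of $e_{x_{t+1}}$, possibly zero.

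Filling in the values of $v$ in lexicographic order gives a short path. However, it creates a sharp front, whose energy exceeds that of $v$ by a factor of order $h$. The next lemma avoids such fronts.

**Lemma 4.2.** *There is a path to $v$ of length $M\lesssim L^2h^d$ such that $\|w_t\|\le1$ for all $t$.*

*Proof.* Set $\delta=1/(2L)$, $q=(1+\delta)/2\le3/4$, and $r_i=2hq^i$. Let $p$ be the first index with $r_p\le1$. Then $r_p>1/2$ and $p\lesssim L$. Therefore,

$$
2^p=\frac{2h}{r_p}(1+\delta)^p\lesssim h . \tag{4.2}
$$

We begin by constructing a tree of open cubes $Q$, of side $r_i$ at depth $i$, together with functions $0\le g_Q\le1$ which vanish outside $Q$. The root is the cube on which $\varphi_{h,a}$ is positive, and its function is $\varphi_{h,a}$.

An interval $(s,s+r)$ is covered by the two intervals $(s,s+qr)$ and $(s+(1-q)r,s+r)$, whose overlap has length $\delta r$. Let $\theta$ equal $1$ to the left of the overlap and $0$ to its right, and let it be affine on the overlap. Assign $\theta$ to the first interval and $1-\theta$ to the second. Taking products over the coordinates, a cube $Q$ of depth $i<p$ receives $2^d$ children. The function of a child is $g_Q$ times the corresponding $d$ cut-off factors. The functions of the children add up to $g_Q$.

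At depth $i$, the Lipschitz constant of $g_Q$ in each coordinate is at most

$$
\frac1h+\sum_{l<i}\frac1{\delta r_l}\le\frac{1}{\delta r_i}\Big(1+\frac q{1-q}\Big)\le\frac{8L}{r_i}.
$$

Since $d\ge2$, estimate (4.1) yields

$$
\|g_Q\|\lesssim L\,r_i^{(d-2)/2}\lesssim L\,h^{(d-2)/2}. \tag{4.3}
$$

Next, list the leaves in depth-first order. The sum of $g_Q$ over an initial segment of this list can be regrouped as a sum over at most $2^d$ cubes of each depth. By (4.3), every such partial sum has norm $\lesssim L^2h^{(d-2)/2}$.

A leaf contains at most one lattice point. Discard the leaves which contain none. Visit the sites of the others in order, moving along shortest lattice paths in $K_v$, and add $g_Q$ on arrival at the leaf $Q$. If the last common ancestor of two consecutive leaves has depth $i$, the transition takes $\lesssim r_i$ steps. Each cube is this ancestor for fewer than $2^d$ transitions. Because $2^dq>2$, the total number of steps is

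$$
\lesssim\sum_{i\le p}2^{di}r_i\lesssim2^{dp}r_p\lesssim h^d,
$$

where we used (4.2). After multiplication by $c_0h^{-(d-2)/2}$, we have a path $(x_t',w_t')$ to $v$ of length $\lesssim h^d$. It satisfies $\|w'_t\|\le b/2$ for some positive integer $b\lesssim L^2$.

Finally, traverse this path $b$ times with amplitude $1/b$, walking back to its first site in $\lesssim h$ steps between passes. During pass number $s+1$, the current function is $(sv+w_t')/b$. Its norm is at most $\|v\|+1/2\le1$. $\square$

### 4.3. From paths to corrections

For $v$ as above, put $U_v=\{x\in V:|x-a|_\infty<h+2\}$ and $H_v=H_{U_v}$. Every patch which meets $K_v$ is contained in $U_v$.

**Lemma 4.3.** *There is a linear operator $E_v$ which preserves $H_v$, is the identity on $H_v^\perp$, and satisfies*

$$
\max\big\{\langle u,v\rangle^2,\ \|u-E_vu\|^2\big\}\le2\big(\|u\|^2-\|E_vu\|^2\big)\qquad\text{for all }u. \tag{4.4}
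$$

*Moreover, for every $0<\eta\le1/2$, there is a schedule with sites in $U_v$, factors in $\{1,2\}$, and length $\lesssim L^2h^d\log^4(\xi/\eta)$, whose error operator $\widetilde E_v$ satisfies $\|\widetilde E_v-E_v\|\le\eta$.*

*Proof.* Take the path of Lemma 4.2. Since $\|w_t\|\le1$, we can choose $c_t\in\mathbb R$ such that

$$
y_t=w_t+c_te_{x_t}
$$

has norm one. We take $y_0=e_{x_0}$. The difference $y_{t+1}-y_t$ is supported on $\{x_t,x_{t+1}\}$, and hence in a patch contained in $U_v$. If it is nonzero, the reflection along it maps $y_t$ to $y_{t+1}$, because these vectors have equal norms.

Let $G$ be the ordered product of these reflections. Then $Ge_{x_0}=y_M$, and so $G(I-P_{x_0})G^{-1}=I-P_{y_M}$. Define

$$
E_v=(I-P_{y_M})(I-P_{x_M}).
$$

Both $y_M$ and $e_{x_M}$ belong to $H_v$, which gives the invariance properties.

To prove (4.4), write $u'=(I-P_{x_M})u$ and $\sigma=\langle u,e_{x_M}\rangle$, and set $\rho=\langle u',y_M\rangle$. Because $u'\perp e_{x_M}$ and $w_M=v$, we have $\rho=\langle u',v\rangle$. It follows that

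$$
\|u\|^2-\|E_vu\|^2=\sigma^2+\rho^2,\qquad \langle u,v\rangle=\rho+\sigma\langle e_{x_M},v\rangle,\qquad\|u-E_vu\|\le|\sigma|+|\rho| .
$$

These relations imply (4.4).

Now replace each reflection in $G$ by its surrogate from Proposition 3.2, with $\varepsilon=\eta/(2M)$, and call the product $\widetilde G$. All factors are isometries, so $\|\widetilde G-G\|\le\eta/2$. The inverse $\widetilde G^{-1}=\widetilde G^*$ is the same product of point reflections in reverse order. Therefore,

$$
\widetilde E_v=\widetilde G\,(I-P_{x_0})\,\widetilde G^{-1}(I-P_{x_M})
$$

is the error operator of a schedule with factors in $\{1,2\}$, and $\|\widetilde E_v-E_v\|\le\eta$. Its length is $\lesssim M\log^4(2M/\eta)\lesssim L^2h^d\log^4(\xi/\eta)$. $\square$

For $v=e_x/2\in\mathcal B_0$, we set $U_v=\{x\}$, $H_v=H_{\{x\}}$, and $E_v=\widetilde E_v=I-P_x$. Estimate (4.4) holds in this case as well.

## 5. Work estimates

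In this section, we first combine the surrogate corrections into a cycle and prove the main result. We then show that no single relaxation factor can achieve the same.

### 5.1. The upper bound

**Theorem 5.1.** *For every matrix (2.1) in dimension $d\ge2$, there is a schedule with all factors in $\{1,2\}$ and length*

$$
T\lesssim N\log^8(2\xi)
$$

*such that $\|W\|\le1/2$. Consequently, for every right-hand side and every initial guess, $\lesssim N\log^8(2\xi)\log(1/\varepsilon)$ point relaxations reduce the energy norm of the error by any given factor $\varepsilon\le1/2$.*

*Proof.* Say that two members $v,v'$ of the same $\mathcal B_j$ conflict if a site of $U_v$ is equal or adjacent to a site of $U_{v'}$. Each member has $\lesssim1$ conflicts. Hence, $\mathcal B_j$ can be split into $\lesssim1$ conflict-free *batches*. Number all batches $\beta=1,\dots,B$ by increasing level $j$. Then $B\lesssim L$.

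Within a batch, the spaces $H_v$ are mutually orthogonal. The products $E_\beta=\prod_{v\in\beta}E_v$ and $\widetilde E_\beta=\prod_{v\in\beta}\widetilde E_v$ are therefore block diagonal with respect to these spaces. In particular,

$$
\|\widetilde E_\beta-E_\beta\|\le\eta, \tag{5.1}
$$

regardless of the size of the batch. Applying (4.4) in each block and summing, we also obtain

$$
\max\Big\{\sum_{v\in\beta}\langle u,v\rangle^2,\ \|u-E_\beta u\|^2\Big\}\le2\big(\|u\|^2-\|E_\beta u\|^2\big). \tag{5.2}
$$

We first analyze the exact cycle $E=E_B\cdots E_1$, by the argument of [4]. Fix $u$, and define

$$
u^{(0)}=u,\qquad u^{(\beta)}=E_\beta u^{(\beta-1)},\qquad D_\beta=\|u^{(\beta-1)}\|^2-\|u^{(\beta)}\|^2 .
$$

With the coefficients of Lemma 4.1, let $\psi_\beta=\sum_{v\in\beta}\alpha_vv$ and $\tau_\beta=\sum_{\beta'>\beta}\psi_{\beta'}$. Orthogonality within a batch gives $\|\psi_\beta\|\lesssim\|u\|$. Each $\tau_\beta$ consists of a bounded number of terms $\psi_{\beta'}$ and a tail $u_{j+1}+\dots+u_J$, so $\|\tau_\beta\|\lesssim\|u\|$ as well.

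Since $u=\sum_\beta\psi_\beta$, summation by parts gives

$$
\|u\|^2=\sum_\beta\langle u^{(\beta-1)},\psi_\beta\rangle+\sum_\beta\langle u^{(\beta-1)}-u^{(\beta)},\tau_\beta\rangle .
$$

By (5.2) and the Cauchy–Schwarz inequality, the terms with index $\beta$ are $\lesssim D_\beta^{1/2}\|u\|$. Hence,

$$
\|u\|^2\lesssim B\sum_\beta D_\beta=B\big(\|u\|^2-\|Eu\|^2\big).
$$

Thus $\|E\|\le1-c/L$ for a constant $c\in(0,1]$ depending only on $d$ and $\Lambda$.

Choose $\eta=c/(2BL)$, and let $\widetilde E=\widetilde E_B\cdots\widetilde E_1$. All of the operators involved have norm at most one, so (5.1) implies

$$
\|\widetilde E\|\le\|E\|+B\eta\le1-\frac c{2L}.
$$

Because $\log(\xi/\eta)\lesssim L$, the length of the schedule for $\widetilde E$ is

$$
\lesssim N+\sum_{j=1}^JNh_j^{-d}\cdot L^2h_j^d\cdot L^4\lesssim NL^7 .
$$

Repeating it $\lceil2L/c\rceil$ times gives $\|W\|\le e^{-1}<1/2$. $\square$

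**Remark 5.2.** The endpoint $\omega=2$ is not essential. Replacing it by $2-\gamma$ changes each $\widetilde E_v$ by $\lesssim\gamma L^6\xi^d$, while the proof tolerates errors of order $L^{-2}$. Hence, the theorem also holds with the factors $1$ and $2-c'\xi^{-d-1}$, for a small constant $c'>0$.

### 5.2. Lower bounds

**Theorem 5.3.** *Consider any schedule of length $T$ with $\|W\|\le1/2$.*

*(a) If $\omega_t\le2-\gamma$ for all $t$, where $0<\gamma\le1$, then $T\gtrsim\gamma N\xi^2$.*

*(b) If all $\omega_t$ are equal, then $T\gtrsim N\xi$.*

*Proof.* Let $g$ solve $\mathsf Ag=1$, so that $\langle g,u\rangle=\sum_xu(x)$. Then

$$
\|g\|^2=\sup_{u\ne0}\frac{\big(\sum_xu(x)\big)^2}{\|u\|^2}\gtrsim N\xi^2 .
$$

For the last inequality, take $u=1$ in case (P) and $u(x)=\prod_i\sin(\pi x_i/n)$ in case (D).

Apply the schedule to the error $g_0=g$, and write $g_t=g_{t-1}+\delta_t1_{x_t}$. Since $\|g_T\|\le\|g\|/2$,

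$$
\sum_t|\delta_t|\ge\langle g,g-g_T\rangle\ge\tfrac12\|g\|^2 . \tag{5.3}
$$

Under the assumption in (a),

$$
\|g_{t-1}\|^2-\|g_t\|^2=\omega_t(2-\omega_t)\|P_{x_t}g_{t-1}\|^2\ge\frac\gamma2\|g_t-g_{t-1}\|^2\ge\gamma\delta_t^2,
$$

because $\mathsf A_{xx}\ge2$. Hence, $\sum_t\delta_t^2\le\|g\|^2/\gamma$. Together with (5.3) and the Cauchy–Schwarz inequality, this gives $T\ge\gamma\|g\|^2/4$, which proves (a).

For (b), let $\omega$ be the common factor. If $\omega\le2-1/(2\xi)$, apply (a). Otherwise, we use Kahan's determinant argument [14]. Each update has determinant $1-\omega$, so

$$
2^{-N}\ge|\det W|=(\omega-1)^T\ge\Big(1-\frac1{2\xi}\Big)^T\ge2^{-T/\xi}.
$$

Therefore, $T\ge N\xi$. $\square$

**Remark 5.4.** Theorem 5.1 is false for $d=1$. Take case (D) with $\kappa\equiv1$ and $m=0$. Then $g(x)=x(n-x)/2$, its increments are at most $n/2$ in modulus, and $\|g\|^2\gtrsim n^3$. An update with $\omega\in[0,2]$ replaces two neighboring increments by convex combinations of them. Hence, $|\delta_t|\le n$ for all $t$, and (5.3) gives $T\gtrsim n^2$ for every schedule with $\|W\|\le1/2$.

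## 6. Sampling the free field

In this section, we apply the work estimates to the Gaussian measure $\pi$ on $\mathbb R^V$ with density proportional to $\exp(-\|u\|^2/2)$. For $\kappa\equiv1$, this is the lattice free field of mass $m$. Adler's update [1] at the site $x$ is

$$
u\leftarrow(I-\omega P_x)u+\sqrt{\omega(2-\omega)}\,\zeta\,e_x, \tag{6.1}
$$

where $\zeta$ is an independent standard normal variable. It changes only $u(x)$ and reads only the neighboring values. It preserves $\pi$, since $(I-\omega P_x)^2+\omega(2-\omega)P_x=I$. The choices $\omega=1$ and $\omega=2$ are the heat-bath and microcanonical updates, respectively.

Let $\mathcal M$ be the Markov operator obtained by running a schedule with the updates (6.1), and let $L^2_0(\pi)$ be the space of square-integrable observables with mean zero. The following link between solvers and samplers is well known; cf. [10].

**Proposition 6.1.** *The norm of $\mathcal M$ on $L_0^2(\pi)$ equals $\|W\|$.*

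*Proof.* The schedule maps $u\sim\pi$ to $u'=Wu+\chi\sim\pi$, where $\chi$ is a centered Gaussian vector independent of $u$. Expand $u$ in the right singular vectors of $W$, and $u'$ in the left singular vectors. The coordinates then form independent pairs of standard normal variables, whose correlations are the singular values $\sigma_i$ of $W$.

By Mehler's formula [13, Chapter 4], $\mathcal M$ maps the product of normalized Hermite polynomials of degrees $\nu_i$ in the coordinates of $u'$ to $\prod_i\sigma_i^{\nu_i}$ times the same product in the coordinates of $u$. The nonconstant products form orthonormal bases of $L^2_0(\pi)$, and the largest multiplier among them is $\max_i\sigma_i$. $\square$

**Corollary 6.2.** *For $d\ge2$, there is a fixed sequence of $\lesssim N\log^8(2\xi)$ single-site heat-bath and microcanonical updates such that*

$$
\|\mathcal M^sF\|_{L^2(\pi)}\le2^{-s}\|F\|_{L^2(\pi)}\qquad\text{for all }F\in L^2_0(\pi)\text{ and }s\in\mathbb N .
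$$

*In contrast, any fixed sequence of updates (6.1) with a single factor $\omega$ which satisfies this estimate has length $\gtrsim N\xi$.*

*Proof.* Combine Proposition 6.1 with Theorems 5.1 and 5.3. $\square$

Thus, measured in updates per site, the exponential and integrated autocorrelation times of every observable are $\lesssim\log^8(2\xi)$. The bound is uniform in $n$, so the infinite-volume limit may be taken before $m\to0$, as in [11]. Both dynamical exponents are zero.

## 7. Implementation

Running the schedule requires only the update (2.3) or (6.1). Its construction is also inexpensive in order of magnitude. The paths of Lemma 4.2 are explicit. Each $c_t$ solves a quadratic equation whose coefficients, $\|w_t\|^2$ and $\langle w_t,e_{x_t}\rangle$, can be updated from one stencil. Each surrogate reflection is computed from one matrix $\mathsf A_U$ by the recursion in Appendix A. If standard functions and factorizations of $k\times k$ matrices are counted at unit cost, this recursion takes $\lesssim\log^4(1/\varepsilon)$ operations. The whole cycle can then be generated in $\lesssim NL^7$ operations.

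The length of the initial products in that recursion is bounded by a compactness argument. We have not estimated it, and we have not tried to optimize the exponent $8$.

## Appendix A. Proofs

*Proof of Proposition 3.2.* Identify $H_U$ with Euclidean $\mathbb R^k$ through $\mathsf A_U^{1/2}$. The reflections $S_x$ then depend continuously on $\mathsf A_U\in\mathcal K$. A *word* will mean a product of an even number of them. The inverse of a word is a word of the same length. Since $S_xS_v\in SO(k)$ for any $x\in U$, it suffices to approximate every element of $SO(k)$ by a short word.

Fix $\varepsilon_0\in(0,1/2]$, to be chosen below depending only on $k$. By Lemma 3.1, for each matrix in $\mathcal K$, finitely many words form an $\varepsilon_0/2$-net of $SO(k)$. The same words form an $\varepsilon_0$-net for all nearby matrices. By compactness, there is an $\ell_0\lesssim1$ such that the words of length at most $\ell_0$ form an $\varepsilon_0$-net for every matrix in $\mathcal K$.

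Next, we show that every skew-symmetric $X$ can be written as

$$
X=[Y,Z],\qquad\|Y\|,\|Z\|\lesssim\|X\|^{1/2}, \tag{A.1}
$$

with $Y$ and $Z$ skew-symmetric. We use two orthogonal Cartan subalgebras, as in [6]. Let $J_{p,q}$, $p<q$, be the standard basis of the skew-symmetric matrices, and recall that $k$ is odd. After an orthogonal change of basis, $X$ is a linear combination of the $J_{2l-1,2l}$. Put

$$
Y_0=\sum_{l=1}^{(k-1)/2}l\,J_{2l,2l+1}.
$$

A skew-symmetric matrix commuting with $Y_0$ preserves the eigenspaces of $Y_0^2$. Hence, the kernel of $Z\mapsto[Y_0,Z]$ is spanned by the $J_{2l,2l+1}$. This map is skew-adjoint in the Frobenius inner product, and $X$ is orthogonal to its kernel. Therefore, $X=[Y_0,Z_0]$ with $\|Z_0\|\lesssim\|X\|$. Rescaling $Y_0$ and $Z_0$ gives (A.1).

We now follow [7]. Suppose that the words of length at most $\ell$ form an $\epsilon$-net, where $\epsilon\le1/2$. Given $R\in SO(k)$, choose such a word $\widetilde R$ within distance $\epsilon$. Then $R\widetilde R^{-1}=\exp X$ with $\|X\|\le2\epsilon$. With $Y,Z$ from (A.1), put $a=\exp Y$ and $b=\exp Z$. Taylor expansion gives

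$$
aba^{-1}b^{-1}=\exp X+O(\epsilon^{3/2}).
$$

Choose words $\tilde a,\tilde b$ of length at most $\ell$ within distance $\epsilon$ of $a,b$. The matrices $a-I$ and $b-I$ have norm $O(\epsilon^{1/2})$, and

$$
aba^{-1}b^{-1}-I=[a-I,\,b-I]\,a^{-1}b^{-1}.
$$

Thus, replacing $a,b$ by $\tilde a,\tilde b$ changes the left-hand side by $O(\epsilon^{3/2})$. It follows that the word $\tilde a\tilde b\tilde a^{-1}\tilde b^{-1}\widetilde R$, of length at most $5\ell$, is within $C_1\epsilon^{3/2}$ of $R$. Here, $C_1\ge1$ depends only on $k$.

Choose $\varepsilon_0=1/(2C_1^2)$. By induction, the words of length at most $5^i\ell_0$ form a net of radius $2^{-(3/2)^i}$. The claim follows because $\log5/\log(3/2)<4$. $\square$

*Proof of Lemma 4.1.* If $J=0$, take $u_0=u$ and use (2.2). Assume that $J\ge1$, and let $\bar u$ be the continuous piecewise multilinear interpolant of $u$ on the unit grid. In this proof, $\|\cdot\|_0$ denotes the $L^2(\Omega)$-norm. By (2.1) and (2.2),

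$$
\|\nabla\bar u\|_0+\xi^{-1}\|\bar u\|_0\lesssim\|u\| .
$$

Let $X_j$ be the span of the functions $\varphi_{h_j,a}$ on $\Omega$, so that $X_1\supset\dots\supset X_J$. Let $\bar u_j\in X_j$ be the Clément interpolant [5], whose coefficient at $a$ is the mean of $\bar u$ over the support of $\varphi_{h_j,a}$. The Poincaré and Friedrichs inequalities on patches of cells give the usual estimate

$$
\|\bar u-\bar u_j\|_0+h_j\|\nabla\bar u_j\|_0\lesssim h_j\|\nabla\bar u\|_0 . \tag{A.2}
$$

Define $u_0$ as the restriction of $\bar u-\bar u_1$ to $V$. For $1\le j\le J$, define $u_j$ as the restriction of $\bar u_j-\bar u_{j+1}\in X_j$, where $\bar u_{J+1}=0$.

By (A.2), and because $h_J>\xi/8$, we have $\|\bar u_j-\bar u_{j+1}\|_0\lesssim h_j\|u\|$ for $1\le j\le J$. The hat functions are stable in $L^2$; that is,

$$
h_j^d\sum_a\lambda_a^2\lesssim\Big\|\sum_a\lambda_a\varphi_{h_j,a}\Big\|_0^2 .
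$$

With the normalization of $\mathcal B_j$, these two bounds give the coefficient estimate for $j\ge1$.

It remains to pass from integrals to grid values. Let $F$ be continuous and piecewise multilinear on a grid of spacing $1$ or $h_1\in[1,2)$. Equivalence of norms on each cell gives

$$
\sum_Q\sup_Q|F|^2\lesssim\|F\|_0^2,\qquad\sum_Q\sup_Q|\nabla F|^2\lesssim\|\nabla F\|_0^2, \tag{A.3}
$$

where $Q$ runs over the unit cells of $\Omega$. For $j\ge1$, the tail $u_j+\dots+u_J$ is the restriction of $\bar u_j\in X_1$. By (A.3) and (A.2), its energy norm is $\lesssim\|\nabla\bar u_j\|_0+\xi^{-1}\|\bar u_j\|_0\lesssim\|u\|$. For $j=0$, the tail is $u$ itself.

Finally, if $x$ is a vertex of the unit cell $Q$, then

$$
|u_0(x)|\lesssim\|\bar u-\bar u_1\|_{L^2(Q)}+\sup_Q|\nabla\bar u|+\sup_Q|\nabla\bar u_1| .
$$

Squaring, summing, and using (A.2) and (A.3), we obtain $\sum_xu_0(x)^2\lesssim\|u\|^2$. Since $\|1_x\|\lesssim1$, this is the coefficient estimate for $j=0$. $\square$
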